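\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[margin=1.2in]{geometry}

\newcommand{\inv}{^{-1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\BS}{BS}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\QI}{QI}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\title{Quasi-isometric rigidity of $S$-arithmetic Borel subgroups}
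\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The groups $\BS(1,p)$, the lamplighter groups $\F_q\wr\Z$ and the lattices in Sol are, up to commensurability, groups of $S$-integral points of a Borel subgroup of $\PGL_2$. We consider Borel subgroups of Chevalley groups of rank at least two over global fields, and prove that every quasi-isometry between their $S$-arithmetic subgroups is at bounded distance from a unique isomorphism of the ambient locally compact groups. This computes the quasi-isometry groups and gives the quasi-isometry classification. We deduce that a finitely generated group quasi-isometric to one of these groups is, up to finite index and finite kernel, a uniform lattice in the same solvable group. The results cover both polycyclic groups and groups that are not finitely presented, as predicted by Wortman.
\end{abstract}

\maketitle

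\section{Introduction}

Our subject is the large-scale rigidity of the higher rank relatives of the solvable Baumslag-Solitar groups. Let $K$ be a global field, and let $S$ be a finite set of at least two places of $K$ that includes the archimedean ones. Write $\OO_S$ for the ring of $S$-integers, $|\cdot|_v$ for the modulus of the completion $K_v$, and $K_S=\prod_{v\in S}K_v$. Let $\Phi$ be an irreducible reduced root system with simple roots $\Delta$, and let $\bB=\bU\rtimes\bT$ be the Borel subgroup of the adjoint Chevalley group of type $\Phi$. We assume throughout that $\operatorname{char}K\neq 2$ if $\Phi$ is not simply laced, and that $\operatorname{char}K\ne3$ if $\Phi=G_2$. The solvable group $\bB(\OO_S)$ is a uniform lattice in the compactly generated group
$$G=\bU(K_S)\rtimes T^1,\qquad\text{where}\quad T^1=\Big\{t\in\bT(K_S)\ \Big|\ \prod_{v\in S}|\alpha(t)|_v=1\text{ for all }\alpha\in\Delta\Big\}.$$
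The basic example is the upper triangular group $\bB_n\subset\PGL_n$.

The groups $\bB_2(\Z[1/p])$, $\bB_2(\F_q[t,t\inv])$ and $\bB_2(\Z[\sqrt2])$ are commensurable to $\BS(1,p)$, to a lamplighter group and to a lattice in Sol. They have far more symmetry than $G$ displays. For instance, $\BS(1,p)$ is a lattice in the isometry group of a model space $X_p$, and Caplinger \cite{Caplinger} showed that $\Isom^+(X_n)$ is not linear and that strong rigidity can fail for its lattices. Our first theorem says that in higher rank there is no extra symmetry, even on the large scale. Primes will denote the objects attached to a second triple $(K',S',\Phi')$.

\begin{theorem}[\textbf{Quasi-isometries are algebraic}]
\label{thm:main}
Suppose that $\Phi$ and $\Phi'$ have rank at least two. Then every quasi-isometry $G\to G'$ is at bounded distance from a unique isomorphism of topological groups. Up to conjugation by $\bB'(K'_{S'})$, this isomorphism is induced by an isomorphism of topological rings $K_S\to K'_{S'}$ and an isomorphism of Dynkin diagrams $\Delta\to\Delta'$. In particular,
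$$\QI(\bB(\OO_S))\cong\Aut(G)\cong\bB(K_S)\rtimes\big(\Aut(K_S)\times\Aut(\Delta)\big).$$
\end{theorem}

For example, if $n\geq3$, the quasi-isometry group of the polycyclic group $\bB_n(\Z[\sqrt2])$ is the Lie group $(\bB_n(\R)\times\bB_n(\R))\rtimes(\Z/2)^2$.

\begin{corollary}[\textbf{Classification}]
\label{cor:classification}
In rank at least two, $\bB(\OO_S)$ and $\bB'(\OO'_{S'})$ are quasi-isometric if and only if $\Phi\cong\Phi'$ and $K_S\cong K'_{S'}$ as topological rings.
\end{corollary}

Thus the geometry of $\bB(\OO_S)$ remembers exactly the root system and the local fields. It does not distinguish $\Z[\sqrt2]$ from $\Z[\sqrt3]$. It does distinguish $\F_2[t,t\inv]$ from $\F_4[t,t\inv]$, although the two lamplighter groups are commensurable.

\subsection*{Rigidity of lattices.} Theorem \ref{thm:main} also controls the other groups that share this geometry.

\begin{theorem}[\textbf{Quasi-isometric rigidity}]
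\label{thm:rigidity}
Suppose that $\Phi$ has rank at least two, and let $\Lambda$ be a compactly generated locally compact group quasi-isometric to $\bB(\OO_S)$.
\begin{enumerate}
\item An open subgroup of finite index in $\Lambda$ admits a continuous proper homomorphism to $G\rtimes\Aut(K_S)$ with cocompact image.
\item If $\Lambda$ is discrete, then a subgroup of finite index in $\Lambda$ maps with finite kernel onto a uniform lattice in $G$. In particular, $\Lambda$ is virtually solvable.
\end{enumerate}
\end{theorem}

In positive characteristic the compact group $\Aut(K_S)$ is infinite and not virtually solvable, so part 2 requires a separate argument. It applies to $\bB_n(\F_q[t,t\inv])$ for $n\ge3$, a group which is not finitely presented \cite{Bux}. It is false for $n=2$, since $\F_q\wr\Z$ has a Cayley graph in common with $F\wr\Z$ for every group $F$ of order $q$, abelian or not.

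By part 1, the group $G\rtimes\Aut(K_S)$ plays the role that $\Isom(X_n)$ plays for $\BS(1,n)$. Its uniform lattices satisfy Mostow rigidity.

\begin{corollary}[\textbf{Strong rigidity}]
\label{cor:mostow}
In rank at least two, every isomorphism between uniform lattices in $G\rtimes\Aut(K_S)$ extends to an automorphism of $G\rtimes\Aut(K_S)$.
\end{corollary}

\subsection*{Heights.} The numbers $\log|\alpha(t)|_v$ define a \emph{height homomorphism} $h$ from $G$ to a real vector space $\fa$. Most of the work in this paper goes into the following statement, in which the rank may be one. By a \emph{uniform family} we mean a set of quasi-isometries with common constants.

\begin{theorem}[\textbf{Height rigidity}]
\label{thm:height}
Fix a uniform family of quasi-isometries $G\to G'$. For each $f$ in the family there is a linear isomorphism $\lambda:\fa\to\fa'$, belonging to a fixed finite set, so that for every $\epsilon>0$
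$$|h'f(xa)-h'f(x)-\lambda h(a)|\le\epsilon|h(a)|+C_\epsilon\qquad(x\in G,\ a\in T^1).$$
The constant $C_\epsilon$ depends only on $\epsilon$ and the family.
\end{theorem}

The proof treats all local fields alike and rests on the fact that a quasi-isometry preserves volume up to a constant factor. Volume is exponential in height, so this fact produces inequalities between heights with no multiplicative loss. Ergodic theory supplies the opposite inequalities, and the case of equality is rigid.

\subsection*{Overview.} Section \ref{sec:previous} discusses earlier work and the sources of our methods. Section \ref{sec:prelim} sets up the geometry of $G$. Theorem \ref{thm:height} is proved in Section \ref{sec:height}, where the key points are the volume inequality (Lemma \ref{lem:volume}) and the exclusion of folds (Lemma \ref{lem:nofolds}). In Section \ref{sec:affine} we use the commutator relations to deduce Theorem \ref{thm:main}. Section \ref{sec:lattices} proves Theorem \ref{thm:rigidity} and Corollary \ref{cor:mostow}.

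\section{Previous work}
\label{sec:previous}

\subsection*{Rank one.} Farb and Mosher \cite{FM1,FM2} proved the quasi-isometric rigidity of $\BS(1,n)$, and Taback and Whyte \cite{TW} treated $\bB_2(\Z[1/m])$. Both use coarse separation in a model space. That method is not available for Sol or for lamplighter groups, for which Eskin, Fisher and Whyte \cite{EFW1,EFW2} developed coarse differentiation. Peng \cite{Peng} extended it to a class of abelian-by-abelian Lie groups. Theorem \ref{thm:height} is known for the groups in these papers, with a bounded error. In each case the quasi-isometry group is built from full bilipschitz groups of the boundaries, so the analogue of Theorem \ref{thm:main} is false.

\subsection*{Wortman's theorem.} The closest earlier result is due to Wortman \cite{Wortman}, who computed the quasi-isometry group of $\bB_n(\OO_S)$ for $n\ge3$ and $\OO_S=\Z[1/p]$. It is virtually the product of a real and a $p$-adic solvable Lie group. In the same paper he proposed two analogues: a polycyclic group whose quasi-isometry group should be a solvable real Lie group, and a solvable group that is not finitely presented and should be quasi-isometrically rigid. Theorems \ref{thm:main} and \ref{thm:rigidity} establish both phenomena.

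\subsection*{Polycyclic groups and groups of finite rank.} A recent preprint \cite{OpenAI} proves that a group quasi-isometric to a virtually polycyclic group is virtually polycyclic. The ambient Lie group is allowed to change in that statement. We do not use it, but when $S$ consists of archimedean places our Theorem \ref{thm:height} may overlap with that work. Beyond the polycyclic case rigidity can fail. Dyubina \cite{Dyubina} showed that virtual solvability is not a quasi-isometry invariant, and Le Boudec \cite{LeBoudec} found solvable groups of finite rank that share a cocompact envelope with groups that are not virtually solvable.

\subsection*{Lattice envelopes.} Bader, Furman and Sauer \cite{BFS} classified the locally compact groups that contain an $S$-arithmetic subgroup of a simple group as a lattice. Dymarz \cite{Dymarz} described the cocompact envelopes of $\BS(1,n)$, of lamplighter groups and of certain abelian-by-cyclic groups. Caplinger \cite{Caplinger} classified the lattices in the resulting group $\Isom(X_n)$, and pointed out that the rigidity theorems for $S$-arithmetic groups do not reach this setting. Theorem \ref{thm:rigidity} and Corollary \ref{cor:mostow} are the higher rank counterparts of these results for uniform lattices.

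\subsection*{Sources of the method.} The plan of analyzing a quasi-isometry on large boxes and then aligning the boxes comes from \cite{EFW1,EFW2}. The use of invariant measures on a space of quasi-isometries, together with reduced cohomology, is due to Shalom \cite{Shalom}. The averaging in Lemma \ref{lem:exponent}(2) follows de Cornulier, Tessera and Valette \cite{CTV}. Shadowing was brought to the subject by Farb and Mosher \cite{FM3}, and the observation that commutator relations force boundary maps to be algebraic is Wortman's \cite{Wortman}.

\section{The group $G$ and its boxes}
\label{sec:prelim}

\subsection*{Heights and weights.} Put $N=\bU(K_S)$, $J=\Delta\times S$ and
$$\fa=\Big\{p\in\R^J\ \Big|\ \sum_{v}p_{\alpha,v}=0\text{ for all }\alpha\in\Delta\Big\},\qquad h(nt)=(\log|\alpha(t)|_v)_{(\alpha,v)\in J}.$$
A positive root $\beta=\sum n_\alpha\alpha$ and a place $v\in S$ determine a \emph{weight} $\chi=(\beta,v)$, which we identify with the linear form $p\mapsto\sum n_\alpha p_{\alpha,v}$ on $\fa$. They also determine a \emph{root group} $N_\chi=\bU_\beta(K_v)\cong K_v$. Conjugation by $t\in T^1$ multiplies the modulus on $N_\chi$ by $e^{\chi(h(t))}$. The weights are nonzero, and no two of them are positive multiples of one another. The weights $\chi_j$ with $j\in J$, and their root groups $N_j$, are called \emph{simple}.

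Our assumption on the characteristic says that the nonzero structure constants of $\Phi$ remain nonzero in $K$. The following facts are then standard \cite{Steinberg}.
\begin{enumerate}
\item[(R1)] Each element of $N$ is uniquely a product of elements of the root groups, taken in a fixed order. We call the factors its \emph{coordinates}. Each simple coordinate is a homomorphism.
\item[(R2)] Two root groups $N_\chi,N_\psi$ commute unless $\chi=(\alpha,v)$, $\psi=(\beta,v)$ and $\alpha+\beta$ is a root. In that case, the commutator of $s\in N_\chi$ and $t\in N_\psi$ involves only weights $k\chi+l\psi$ with $k,l>0$, and its coordinate of weight $\chi+\psi$ is $cst$ for a constant $c\neq0$.
\item[(R3)] The simple root groups generate $N$, and the simple root vectors generate the Lie algebra of $\bU$. The group $[N,N]$ is the product of the non-simple root groups. The center of $N$ is $\bU_\theta(K_S)$, where $\theta$ is the highest root.
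\end{enumerate}

Fix a torsion-free subgroup $A\subset\bT(\OO_S)$ of finite index. By the $S$-unit theorem, $h$ maps $A$ isomorphically onto a lattice in $\fa$. For $p\in\fa$ we choose $[p]\in A$ with $h([p])=p+O(1)$. We will work in
$$H=N\rtimes A,$$
which is a unimodular, closed and cocompact subgroup of $G$. The cosets $nA$ are called \emph{flats}. Every root group is contracted by some element of $A$. Consequently $H$ is compactly generated, and the word length $|na|$ is comparable, up to additive constants, to $|h(a)|+\log^+\|n\|$. Here $\|n\|$ is the largest modulus of a coordinate of $n$.

\subsection*{Boxes.} For $j=(\alpha,v)\in J$, let $m_j$ be the coefficient of $\alpha$ in the sum of the positive roots, and set
$$\xi_j=m_j\chi_j.$$
The forms $\xi_j$ span $\fa^*$, and $\sum_v\xi_{\alpha,v}=0$ for each $\alpha$. Let $B_0=\{n\in N\mid\|n\|\le1\}$. For $r\in\R^J$, choose $\tau\in\bT(K_S)$, one entry at a time, with $\log|\alpha(\tau)|_v=r_j/m_j+O(1)$ for each $j=(\alpha,v)$. The \emph{box} with parameters $r$ is
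$$B(r)=\tau B_0\tau\inv.$$
It is a product over the places, and its factor at $v$ depends only on the entries $r_{\alpha,v}$. If $c\in\R$, then $r+c$ means that $c$ is added to every entry. We need four properties of boxes.
\begin{enumerate}
\item[(B1)] $\vol B(r)\asymp\exp\sum_jr_j$. The part of $B(r)$ on which the $j$th simple coordinate lies in a given ball of radius $e^{(r_j-t)/m_j}$ has relative volume $O(e^{-t/m_j})$.
\item[(B2)] Let $x_0,\dots,x_k$ be a path in $H$ with bounded steps, with $k\geq2$, $x_0\in n_0A$ and $\xi_j(h(x_i))\le r_j$ for all $i,j$. Then the path lies in $n_0B(r+O(\log k))A$.
\item[(B3)] The set of $n\in B(r)$ with $nB(r-t)\not\subset B(r)$ has relative volume $O(e^{-ct})$, for some $c>0$.
\item[(B4)] If $f:H\to H'$ is a Borel quasi-isometry and $Y\subset H'$, then $\vol f\inv(Y)=O(\vol(YB_0'))$.
\end{enumerate}
The first three become evident after conjugating by $\tau\inv$. For (B2), the increments of the $N$-component are then bounded, and a product of $k$ bounded elements of $N$ has coordinates polynomially bounded in $k$. For (B4), cover $Y$ by balls centered at a maximal separated subset.

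For a compact set $P\subset\fa$ and a vector $p\in\fa$, define
$$V(P)=\sum_{j\in J}\max_P\xi_j,\qquad\qquad\|p\|=V([0,p])=\sum_j\xi_j(p)^+=\frac12\sum_j|\xi_j(p)|.$$
The function $V$ is translation invariant, and $\|\cdot\|$ is a norm. Let $\cI$ be the finite set of linear isomorphisms $\lambda:\fa\to\fa'$ with
$$\{\xi'_j\circ\lambda\mid j\in J'\}=\{\xi_j\mid j\in J\}.$$
Its elements satisfy $V'(\lambda P)=V(P)$. They are also orthogonal for the Euclidean structures $|p|^2=\sum_j\xi_j(p)^2$, which we use from now on.

\section{Quasi-isometries respect height}
\label{sec:height}

In this section we prove Theorem \ref{thm:height}, with $\lambda\in\cI$. Since $H$ is cocompact in $G$, it suffices to consider a uniform family of quasi-isometries $H\to H'$, with $x\in H$ and $a\in A$. The proof has four steps.
\begin{enumerate}
\item A volume count shows that, on most flats, the heights of $f$ range over a large set.
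\item For each ergodic measure on the space of quasi-isometries, the average slope of $f$ lies in $\cI$.
\item These two facts force the heights of $f$ to be almost affine on most flats of every large box.
\item Neighboring boxes give the same affine map. This removes the word ``most''.
\end{enumerate}

Let $\Gamma=U_0\rtimes A$, where $U_0\subset\bU(\OO_S)$ is a congruence subgroup, and define $\Gamma'$ likewise. Choose a relatively compact Borel set $D\subset N$ so that each $x\in H$ is uniquely $\lfloor x\rfloor d$ with $\lfloor x\rfloor\in\Gamma$ and $d\in D$. After moving each member of our family a bounded distance, we may assume that it has the form $x\mapsto f(\lfloor x\rfloor)$ for a quasi-isometry $f:\Gamma\to\Gamma'$. We enlarge the family to the set $\Sigma$ of all quasi-isometries $\Gamma\to\Gamma'$ with the given constants. By shrinking $U_0$ and $A$, and keeping the induced metric, we can make $\Gamma$ so sparse that every member of $\Sigma$ is injective. This does not affect the conclusion.

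\subsection*{Step 1: the volume inequality.}

\begin{lemma}
\label{lem:volume}
For every $\delta>0$ there is $\delta'>0$ with the following property. Let $f:H\to H'$ be a Borel map in a uniform family, let $P\subset\fa$ be compact and convex, and put $r_j=\max_P\xi_j$. Let $R$ be large, let $s\in\R^{J'}$, and let $E\subset B(Rr)$ have relative volume at least $\delta$. Suppose that
$$\xi'_j\big(h'f(n[Rp])\big)\le Rs_j\qquad(n\in E,\ p\in P,\ j\in J').$$
Then there are $n'\in N'$ and a subset $E'\subset E$, of relative volume at least $\delta'$ in $B(Rr)$, so that
$$f(n[Rp])\in n'B'(Rs+O(\log R))A'\qquad(n\in E',\ p\in P).$$
Moreover $\sum_js_j\ge V(P)-O(\log R/R)$.
\end{lemma}

\begin{proof}
We first choose a word $j_1,\dots,j_\ell$ in $J$ so that the product map $N_{j_1}\times\dots\times N_{j_\ell}\to N$ is a submersion almost everywhere. We may work at one place at a time. By (R3), there are group elements $u_i$ and simple root groups whose conjugates by the $u_i$ have tangent lines spanning the Lie algebra. Multiply these conjugates together, write each $u_i^{\pm1}$ as a product of simple root elements, and regard every letter as a variable. This gives a polynomial map which is a submersion at one point, hence almost everywhere. In particular, if the $y_i$ are independent and uniform in the unit balls of the $N_{j_i}$, then the law of $y_1\cdots y_\ell$ is absolutely continuous.

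Conjugate by $\tau\inv$, so that $B(Rr)$ becomes $B_0$. Put $E_\ell=E$. Let $E_{i-1}$ be the set of $n\in E_i$ for which $ny_i\in E_i$ with probability at least $\delta_1$. Each coset of $N_{j_i}$ meets $B_0$ in a bounded number of pieces of diameter at most $1$. If a piece meets $E_i\setminus E_{i-1}$, then $E_i$ has measure $O(\delta_1)$ in that piece. By Fubini's theorem, $\vol(E_i\setminus E_{i-1})=O(\delta_1)$. So if $\delta_1$ is small compared to $\delta$, there is a point $n_0\in E_0$. With probability at least $\delta_1^\ell$, all the points $n_0y_1\cdots y_i$ lie in $E$. By absolute continuity, the endpoints of these walks form a set $E'$ of relative volume at least some $\delta'(\delta)$.

Now undo the conjugation. The flats $nA$ and $ny_iA$ are at bounded distance at the height $Rp$, where $p\in P$ maximizes $\xi_{j_i}$. Hence any point $n[Rp]$ with $n\in E'$ and $p\in P$ is joined to a fixed point of $n_0A$ by a path of $O(R)$ bounded steps inside $E[RP]$. Applying (B2) to the image of this path gives the first assertion.

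Fix $p\in P$. The set $E'[Rp]$ has volume at least a constant times $e^{RV(P)}$. Its image lies in $n'B'(Rs+O(\log R))A'$ and has only polynomially many $A'$-components, each of which satisfies $\xi_j'\circ h'\le Rs_j$. By (B1) and (B4), we get $e^{RV(P)}\le R^{O(1)}\exp(R\sum s_j)$.
\end{proof}

\subsection*{Step 2: average slopes lie in $\cI$.}

Suppose that $\Gamma$ acts ergodically on the right on a standard probability space $(X,\mu)$, preserving $\mu$. Let $c:X\times\Gamma\to\Gamma'$ be a cocycle for which the maps $c(\omega,\cdot)$ form a uniform family. The induced action of $H$ on $\Omega=X\times D$ is
$$(\omega,d)x=(\omega\lfloor dx\rfloor,\ \lfloor dx\rfloor\inv dx).$$
It is ergodic and preserves the product probability measure. The function $b((\omega,d),x)=h'c(\omega,\lfloor dx\rfloor)$ is an $\fa'$-valued cocycle over this action.

\begin{lemma}
\label{lem:exponent}
There is a linear map $\lambda:\fa\to\fa'$, the \emph{slope} of $c$, with the following properties.
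\begin{enumerate}
\item $\|b(\cdot,x)-\lambda h(x)\|_{L^1}=o(|x|)$ as $x\to\infty$ in $H$.
\item There are bounded functions $u_R:X\to\fa'$ so that, for each $\gamma\in\Gamma$, the function $h'c(\omega,\gamma)-\lambda h(\gamma)+u_R(\omega\gamma)-u_R(\omega)$ tends to $0$ in $L^1(X)$ as $R\to\infty$. In particular, $h'c(\cdot,\gamma)$ has mean $\lambda h(\gamma)$.
\item $V'(\lambda P)\ge V(P)$ for every compact convex $P\subset\fa$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a\in A$, the ergodic theorem gives a limit $\ell_a=\lim_{t\to\infty}b(\cdot,a^t)/t$ in $L^1$. Since $A$ is abelian, $\ell_a$ is $A$-invariant and additive in $a$. Each root group is contracted by an element of $A$, so by Mautner's lemma an $A$-invariant function is $H$-invariant. Thus $\ell_a$ is a constant $\lambda h(a)$. Put $b_0=b-\lambda h$. The function $x\mapsto\|b_0(\cdot,x)\|_{L^1}$ is subadditive, and it is sublinear on $A$. Every $x\in H$ is a product of a bounded number of bounded elements and of elements of $A$ of length $O(|x|)$. This proves (1).

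Let $F_R=B(kR)\{a\in A\mid|h(a)|\le R\}$, where $k$ is a large constant and all the parameters of the box equal $kR$. The elements of $F_R$ have length $O(R)$. By (B3), right translation by $x$ changes $F_R$ by a fraction $O(1/R)$, uniformly for $x$ in a compact set. Let $w_R$ be the average of $b_0(\cdot,g)$ over $g\in F_R\inv$. For $o\in\Omega$, the quantity $b_0(o,x)+w_R(ox)-w_R(o)$ is the difference between the averages of $b_0(o,\cdot)$ over $xF_R\inv$ and over $F_R\inv$. By (1), its $L^1$ norm is $O(1/R)\cdot o(R)$. Now let $u_R(\omega)$ be the average of $w_R(\omega,d)$ over $d\in D$. Take $x=d\inv\gamma d'$, so that $(\omega,d)x=(\omega\gamma,d')$, and average over $d,d'\in D$. The pair $((\omega,d),x)$ has bounded density on $\Omega\times D\inv\gamma D$, so (2) follows.

For (3), let $r_j=\max_P\xi_j$ and $\eta>0$. Apply (1) to the elements $n[Rp]$, where $n\in B(Rr)$ and $p$ ranges over a fine finite net in $P$. For large $R$, Fubini's theorem gives a point $o\in\Omega$ so that, for at least half of all $n$, we have $|b(o,n[Rp])-R\lambda p|\le\eta R$ for all $p\in P$. Lemma \ref{lem:volume} then yields $V'(\lambda P)\geq V(P)-O(\eta)$.
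\end{proof}

From now on, let $X=\{f\in\Sigma\mid f(e)=e\}$, which is compact in the topology of pointwise convergence. The group $\Gamma$ acts by $(f\gamma)(x)=f(\gamma)\inv f(\gamma x)$, and $c(f,\gamma)=f(\gamma)$ is a cocycle.

\begin{proposition}
\label{prop:slope}
For every ergodic invariant probability measure $\mu$ on $X$, the slope $\lambda$ lies in $\cI$.
\end{proposition}

\begin{proof}
The groups $\Gamma$ and $\Gamma'$ act on $\Sigma$ by pre- and post-composition with left translations, and $X$ is a fundamental domain for $\Gamma'$. So $\mu$ extends to a measure on $\Sigma$ which is invariant and ergodic under $\Gamma\times\Gamma'$. Enumerate $\Gamma'$ in order of length, and let $X'$ be the set of $f\in\Sigma$ for which $f(e)$ is the first element of $f(\Gamma)$. Since the members of $\Sigma$ are injective, $X'$ is a fundamental domain for $\Gamma$. It contains $X$ and is covered by finitely many $\Gamma'$-translates of $X$, so it has finite positive measure.

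For $f\in X'$ and $y\in\Gamma'$, there is a unique $\gamma=c'(f,y)$ for which the map $f\cdot y:x\mapsto y\inv f(\gamma x)$ lies in $X'$. This defines an ergodic measure-preserving action of $\Gamma'$ on $X'$, with cocycle $c'$. The map $c'(f,\cdot)$ is a quasi-inverse of $f$, so Lemma \ref{lem:exponent} provides a slope $\lambda':\fa'\to\fa$ for $c'$.

Write $\hat f=f(e)\inv f\in X$, and consider the bounded function $\rho(f)=h'f(e)+u_R(\hat f)$ on $X'$. With $\gamma=c'(f,y)$, we have
$$\rho(f\cdot y)-\rho(f)=-h'(y)+\lambda h(\gamma)+\Big(h'c(\hat f,\gamma)-\lambda h(\gamma)+u_R(\hat f\gamma)-u_R(\hat f)\Big).$$
Average this over $X'$. The left side has mean $0$. For fixed $y$ the element $\gamma$ takes finitely many values, so the mean of the last term tends to $0$ as $R\to\infty$. Therefore $h'(y)=\lambda\lambda'h'(y)$, that is, $\lambda\lambda'=1$.

Lemma \ref{lem:exponent}(3), applied to segments, shows that $\lambda$ is injective. So $\lambda'=\lambda\inv$, and the same inequality for $\lambda'$ gives $V'(\lambda P)=V(P)$ for all $P$. In other words, $\sum_jg(\xi_j'\lambda)=\sum_jg(\xi_j)$ for every support function $g$ on $\fa^*$. Differences of support functions are dense among the continuous positively homogeneous functions. Since neither family contains two forms on the same ray, the two families are equal.
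\end{proof}

\subsection*{Step 3: heights are affine on most flats of a box.}

Proposition \ref{prop:slope} alone would allow the heights on a flat to fold, using different elements of $\cI$ in different regions. The next lemma shows that a fold loses volume.

\begin{lemma}
\label{lem:nofolds}
Let $O\subset\fa$ be bounded, open and convex, and let $\kappa:O\to\fa'$ be Lipschitz. Suppose that $D\kappa\in\conv\cI$ almost everywhere, and that $V'(\kappa(I))\ge V(I)$ for every segment $I\subset O$. Then $\kappa$ is affine, with linear part in $\cI$.
\end{lemma}

\begin{proof}
Put $\kappa_j=\xi'_j\circ\kappa$, so that $\sum_j\kappa_j=0$. The first hypothesis makes $\kappa$ $1$-Lipschitz for the norms $\|\cdot\|$. Parameterize a segment $I=[p,p+e]$ by $[0,1]$. Then
$$\|e\|\le\sum_j\Big(\max_I\kappa_j-\kappa_j(p)\Big)\le\sum_j\int_0^1(\partial_e\kappa_j)^+=\int_0^1\|\partial_e\kappa\|\le\|e\|.$$
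So equality holds throughout, which has two consequences.

First, $D\kappa$ is almost everywhere an isometry for $\|\cdot\|$. Its determinant therefore has the same absolute value as that of an element of $\cI$. A convex combination of orthogonal maps with determinant $\pm1$ is orthogonal, and then it equals one of them. Thus $D\kappa\in\cI$ almost everywhere. In particular, $|\nabla\kappa_j|$ is a positive constant almost everywhere.

Second, along each segment, $\kappa_j$ is nondecreasing up to its maximum and nonincreasing afterwards. Thus the sets $\{\kappa_j>t\}$ are convex. Let $\phi\geq0$ be smooth with compact support in $O$, and let $\epsilon>0$. The set $\{\kappa_j+\epsilon\phi>t\}$ contains $\{\kappa_j>t\}$ and agrees with it near $\partial O$. A convex set has no larger perimeter than any bounded set containing it, so the coarea formula (see \cite{Maggi} for both facts) gives
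$$\int_O|\nabla\kappa_j|\le\int_O|\nabla\kappa_j+\epsilon\nabla\phi|.$$
Differentiating at $\epsilon=0$, and using that $|\nabla\kappa_j|$ is constant, we find $\int\nabla\kappa_j\cdot\nabla\phi\ge0$. So each $\kappa_j$ is superharmonic. Their sum is zero, so each is harmonic. Hence $D\kappa$ is continuous, and since it takes values in the finite set $\cI$, it is constant.
\end{proof}

For the rest of the section, fix sequences $f_k\in\Sigma$, $x_k\in H$ and $R_k\to\infty$. All limits are taken along a fixed nonprincipal ultrafilter, and we often write $R$ for $R_k$. The \emph{profile} of $n\in N$ is the function
$$\kappa^k_n(p)=\frac{h'f_k(x_kn[R_kp])-h'f_k(x_k)}{R_k}\qquad(p\in\fa).$$
Fix an order on $\Delta$. Let $\cR\subset\R^J$ be the open convex cone of those $r$ for which the numbers $\sum_vr_{\alpha,v}$ are positive and strictly increasing in $\alpha$. For $r\in\cR$, the polytope $P(r)=\{p\mid\xi_j(p)\le r_j\text{ for all }j\}$ is a product of simplices, one for each $\alpha$, and $\max_{P(r)}\xi_j=r_j$. Let $n$ be uniformly distributed in $B(R_kr)$. On $P(r)$, its profiles are uniformly bounded and within $o(1)$ of uniformly Lipschitz functions. They therefore converge in law to a random Lipschitz map $\kappa^r:P(r)\to\fa'$.

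\begin{lemma}
\label{lem:affinebox}
Almost surely, $\kappa^r$ is affine with linear part in $\cI$.
\end{lemma}

\begin{proof}
We check the hypotheses of Lemma \ref{lem:nofolds} on the interior $O$ of $P(r)$.

Let $Q\subset O$ be a closed cube, and let $F_k=x_kB(Rr)\{a\in A\mid h(a)\in RQ\}$. By (B3), any fixed neighborhood of the boundary of $F_k$ has negligible relative volume. So up to a negligible set, $F_k=\Gamma_kD$ for a F{\o}lner sequence $\Gamma_k$ in $\Gamma$. The distributions of $\hat f_k\gamma$, for $\gamma\in\Gamma_k$, then converge to an invariant probability measure $\mu$ on $X$.

Let $a_1,\dots,a_d$ be a basis of $A$. Let $D_tf(x):\fa\to\fa'$ be the linear map sending $h(a_i)$ to $(h'f(xa_i^t)-h'f(x))/t$. The average of $\dist(D_tf(d),\cI)$ over $d\in D$ is a continuous function of $f\in X$. By Lemma \ref{lem:exponent}(1) and Proposition \ref{prop:slope}, applied to the ergodic components of $\mu$, its integral $\epsilon_t$ tends to $0$ as $t\to\infty$. For fixed $t$, the average of $\dist(D_tf_k,\cI)$ over $F_k$ converges to $\epsilon_t$. On the other hand, the average of $D_tf_k(x_kna)$ over $h(a)\in RQ$ telescopes, and it converges in law to the average of $D\kappa^r$ over $Q$. The expected distance from this last average to $\conv\cI$ is thus at most $\epsilon_t$ for every $t$. Using countably many cubes, we conclude that almost surely $D\kappa^r\in\conv\cI$ almost everywhere.

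Next, suppose that $V'(\kappa^r(I))<V(I)$ with positive probability, for some segment $I\subset O$. Then there is $s\in\R^{J'}$ with $\sum s_j<V(I)$ so that the event $\{\max_I\xi'_j\kappa_n^k<s_j\text{ for all }j\}$ has probability bounded below along the ultrafilter. Put $\tilde r_j=\max_I\xi_j<r_j$. By (B3) and Fubini's theorem, this event has density bounded below in some translate $n_0B(R\tilde r)$. This contradicts Lemma \ref{lem:volume} for the map $x\mapsto f_k(x_k)\inv f_k(x_kn_0x)$. By continuity it suffices to consider countably many segments, so the second hypothesis also holds almost surely.
\end{proof}

\subsection*{Step 4: neighboring boxes agree.}

A slightly smaller box occupies an exponentially small part of a given box, so Lemma \ref{lem:affinebox} does not compare the two directly. We compare them at a height where one place has collapsed and the others are still spread out.

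\begin{lemma}
\label{lem:matching}
There is a single affine map $\kappa:\fa\to\fa'$ so that $\kappa^r=\kappa|_{P(r)}$ almost surely, for every $r\in\cR$.
\end{lemma}

\begin{proof}
Fix $r\in\cR$ and $v\in S$, and put $J_v=\Delta\times\{v\}$. Choose $p\in P(r)$ so that the \emph{gaps} $g_j=r_j-\xi_j(p)$ vanish for $j\in J_v$, and are positive and pairwise distinct for $j\notin J_v$. This is possible because the only constraints are $\sum_wg_{\alpha,w}=\sum_wr_{\alpha,w}$, and these sums are positive and distinct.

Let $r^1,r^2$ be within $\epsilon$ of $r$ and equal outside $J_v$, where $\epsilon$ is small compared to the positive gaps and their differences. Couple uniform points $n_1\in B(Rr^1)$ and $n_2\in B(Rr^2)$ by making them equal at the places other than $v$ and independent at $v$. Let $(\kappa_1,\kappa_2)$ be in the support of the limiting joint law of their profiles. By Lemma \ref{lem:affinebox}, these are affine maps with linear parts $\lambda_1,\lambda_2\in\cI$. We claim that $\kappa_1=\kappa_2$.

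Choose $p_i\in P(r^i)$ within $O(\epsilon)$ of $p$, with $\xi_j(p_i)=r^i_j$ for $j\in J_v$. Then
\begin{equation}\label{eq:close}
d\big(n_1[Rp_1],\,n_2[Rp_2]\big)=O(\epsilon R),
\end{equation}
and so $|\kappa_1(p_1)-\kappa_2(p_2)|=O(\epsilon)$. For $l\in J'$, put $s^i_l=\max_{P(r^i)}\xi'_l\kappa_i$. Since $\lambda_i\in\cI$, we have $\sum_ls^i_l=\sum_jr^i_j$. We first show that, for a constant $C$ independent of $\epsilon$,
\begin{equation}\label{eq:spread}
s^1_l\le\sigma_l\coloneq\max\big(s^2_l,\ \xi'_l\kappa_1(p_1)+C\epsilon\big).
\end{equation}

Fix $\eta>0$, and write $f(x)=f_k(x_k)\inv f_k(x_kx)$. The event that the two profiles are $\eta$-close to $\kappa_1$ and $\kappa_2$ has probability at least some $\delta>0$. Apply Lemma \ref{lem:volume} repeatedly to the set of $n_i$ whose profile is $\eta$-close to $\kappa_i$. Apart from a subset of relative volume $\delta/4$, this set is covered by a bounded number of sets $E'$ as in that lemma. So there is an event, with probability bounded below, on which the profiles are $\eta$-close to the $\kappa_i$ and
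$$f(n_i[Rp_i])\in n_i'B'\big(Rs^i+O(\eta R)\big)A'\qquad(i=1,2),$$
where $n_1',n_2'$ are not random. Let $Y$ be the set of values of $f(n_1[Rp_1])$ on this event. By (B4), the volume of $YB_0'$ is at least a constant times $\exp(R\sum r_j^1)$. By \eqref{eq:close} and the inclusion for $i=2$, the $l$th simple coordinates of the points of $Y$ lie in a ball of radius $\exp(R(\sigma_l+O(\eta))/m_l)$. The same holds for $YB_0'$. If $\sigma_l<s^1_l$, then the inclusion for $i=1$ and (B1) give
$$\vol(YB_0')\le\exp\Big(R\Big(\sum_jr^1_j-\frac{s^1_l-\sigma_l}{m_l}+O(\eta)\Big)\Big).$$
For small $\eta$ and large $R$ this is a contradiction. This proves \eqref{eq:spread}, and the same inequality holds with $1$ and $2$ exchanged.

Let $j\notin J_v$, and let $l$ satisfy $\xi'_l\lambda_1=\xi_j$. Then $s^1_l-\xi_l'\kappa_1(p_1)=g_j+O(\epsilon)$ is much larger than $\epsilon$, so \eqref{eq:spread} gives $s^1_l\le s^2_l$. It follows that $s^2_l-\xi'_l\kappa_2(p_2)$ is also much larger than $\epsilon$, and by symmetry $s^1_l=s^2_l$. If $\xi'_l\lambda_2=\xi_{\tilde\jmath}$, we obtain $g_{\tilde\jmath}=g_j+O(\epsilon)$, so that $\tilde\jmath=j$. Therefore
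$$\xi_l'\kappa_1=\xi_j+s^1_l-r^1_j=\xi_j+s^2_l-r^2_j=\xi'_l\kappa_2.$$
The forms $\xi_j$ with $j\notin J_v$ span $\fa^*$, so the forms $\xi'_l$ that occur here span $(\fa')^*$. This proves the claim.

Taking $r^1=r^2=r$, we see that resampling $n$ at one place does not change the limiting profile. After resampling at every place in turn, we have an independent copy of $n$. So $\kappa^r$ is not random. Changing the parameters at one place at a time then shows that the affine map $\kappa^r$ is locally constant in $r$, and $\cR$ is connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:height}]
Fix $r^0\in\cR$ with positive entries. For $p\in\fa$ and $t>0$, put $r_j=\xi_j(p)+tr^0_j$. Then $r\in\cR$ and $p\in P(r)$, and $d(n[Rp],[Rp])=O(tR)$ for every $n\in B(Rr)$. Letting $t\to0$ in Lemma \ref{lem:matching}, we find that $\lim\kappa^k_e(p)=\kappa(p)$. In particular $\kappa(0)=0$, so $\kappa\in\cI$.

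The sequences $f_k,x_k,R_k$ were arbitrary. So for every $\epsilon>0$ there is $R_0$ with the following property. For all $f\in\Sigma$, $x\in H$ and $R\ge R_0$, there is $\lambda(x,R)\in\cI$ with
$$|h'f(xa)-h'f(x)-\lambda(x,R)h(a)|\le\epsilon R\qquad\text{whenever }|h(a)|\le R.$$
Since $\cI$ is finite, for small $\epsilon$ and large $R_0$ the map $\lambda(x,R)$ is unique and independent of $R$. It is unchanged when $x$ is multiplied on the right by an element of $A$. It is also unchanged when $x$ is multiplied by $y\in N_\chi$, because $xa$ and $xya$ stay at bounded distance on the half-space $\chi(h(a))\geq0$. Hence it does not depend on $x$.
\end{proof}

\section{Quasi-isometries are algebraic}
\label{sec:affine}

We now prove Theorem \ref{thm:main}. Let $f:H\to H'$ be a quasi-isometry, and let $\lambda$ be given by Theorem \ref{thm:height}. A bound is called \emph{uniform} if it depends only on the constants of $f$.

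\subsection*{Step 1: flats go to flats.}

\begin{lemma}
\label{lem:shadow}
There is a unique bijection $F:N\to N'$ so that each $f(nA)$ lies within uniformly bounded distance of $F(n)A'$.
\end{lemma}

\begin{proof}
Choose $a\in A$ so that no weight vanishes on $\lambda h(a)$. Given $x\in H$, write $f(xa^t)=n_ta_t$ for $t\in\Z$. By Theorem \ref{thm:height}, every weight $\chi'$ has a sign so that
$$\pm\big(\chi'(h'a_t)-\chi'(h'a_s)\big)\ge c(t-s)-C\qquad(t\ge s),$$
with uniform constants $c,C>0$. We claim that there is $w\in N'$ for which $a_t\inv w\inv n_ta_t$ is uniformly bounded.

Take a central series $N'=N'_{(1)}\supset N'_{(2)}\supset\cdots$ whose terms are products of root groups and whose quotients are single root groups. Suppose that $w$ works modulo $N'_{(i)}$, and let $N'_{\chi'}$ be the next quotient. Modulo $N'_{(i+1)}$, we can write $w\inv n_t=z_t\cdot a_tb_ta_t\inv$, with $b_t$ bounded and $z_t\in N'_{\chi'}$ central. The path $n_ta_t$ has bounded steps, so $|z_{t+1}-z_t|=O(e^{\chi'(h'a_t)})$. At the end of $\Z$ where $\chi'(h'a_t)\to-\infty$, the elements $z_t$ converge to some $z$, and $|z_t-z|=O(e^{\chi'(h'a_t)})$ for all $t$. Then $wz$ works modulo $N'_{(i+1)}$. The claim follows by induction.

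If $a_t\inv ua_t$ is bounded for some $u\in N'$, then $u=e$. Hence $w$ is unique, and it does not change when the path is replaced by one at finite distance. In particular it depends only on the flat $xA=nA$, and we call it $F(n)$. By uniqueness, the map attached to a quasi-inverse of $f$ is inverse to $F$.
\end{proof}

\begin{lemma}
\label{lem:leaves}
For each weight $\chi$ there is a unique weight $\chi^*$ of $G'$ so that $\chi^*\circ\lambda$ is a positive multiple of $\chi$. For $x\in N$ and $y\in N_\chi$, the element $F_\chi(x,y)=F(x)\inv F(xy)$ lies in $N'_{\chi^*}$. Moreover, there is a uniform constant $C$ so that for $a\in A$
\begin{equation}\label{eq:leaf}
\log|y|\le\chi(h(a))\quad\Longrightarrow\quad\log|F_\chi(x,y)|\le\chi^*(h'f(xa))+C.
\end{equation}
\end{lemma}

\begin{proof}
Let $y\neq e$, so that $w=F(x)\inv F(xy)\ne e$. If $\log|y|\le\chi(h(a))$, then $f(xa)$ and $f(xya)$ are uniformly close. So $a'^{-1}wa'$ is uniformly bounded, where $a'$ is the $A'$-component of $f(xa)$. Apply this to large powers of any $a$ with $\chi(h(a))>0$. By Theorem \ref{thm:height}, every weight $\chi'$ at which $w$ has a nonzero coordinate satisfies $\chi'(\lambda h(a))\ge0$. Thus $\chi'\lambda$ is a positive multiple of $\chi$, and there is at most one such weight. The boundedness of $a'^{-1}wa'$ is now \eqref{eq:leaf}.
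\end{proof}

\subsection*{Step 2: the map $F$ is affine.} From here on the rank is at least two.

\begin{lemma}
\label{lem:affine}
We have $F(n)=F(e)\varphi(n)$, where $\varphi:N\to N'$ is an isomorphism of topological groups with $\varphi(N_\chi)=N'_{\chi^*}$.
\end{lemma}

\begin{proof}
Let $y\in N_\chi$ and $z\in N_\psi$ with $\chi\ne\psi$, and write $yz=zyw$. Evaluating $F$ at $xyz=xzyw$ gives
\begin{equation}\label{eq:square}
F_\chi(x,y)\,F_\psi(xy,z)=F_\psi(x,z)\,F_\chi(xz,y)\cdot F(xzy)\inv F(xzyw).
\end{equation}
If $\chi$ and $\psi$ are linearly dependent, then they belong to different places, as do $\chi^*$ and $\psi^*$. In that case $w=e$ and all the terms commute. Otherwise, the weights in the closed cone spanned by $\chi^*$ and $\psi^*$ define a subgroup of $N'$ on which the $\chi^*$-coordinate is a homomorphism. By (R2), the last factor of \eqref{eq:square} involves only weights in the interior of that cone. In both cases we find
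\begin{equation}\label{eq:invariance}
F_\chi(xz,y)=F_\chi(x,y)\qquad(z\in N_\psi,\ \psi\ne\chi).
\end{equation}
The simple root groups generate $N$. So if $\chi$ is not simple, $F_\chi(x,y)$ does not depend on $x$.

Now let $\chi$ be simple and $y\neq e$. Choose a simple weight $\psi$ at the same place whose root is adjacent in the Dynkin diagram, and choose $z\ne e$ in $N_\psi$. Then $w$ is a nontrivial product of non-simple root elements, so the last factor of \eqref{eq:square} is nontrivial and independent of $x$. By \eqref{eq:invariance}, this factor is the commutator of $F_\chi(x,y)$ and $F_\psi(x,z)$. Multiplying $x$ by an element of $N_\chi$ changes neither the commutator nor $F_\psi(x,z)$. By (R2), these two determine $F_\chi(x,y)$. Together with \eqref{eq:invariance}, this shows that $F_\chi(x,y)$ does not depend on $x$ in this case either.

It follows that $\varphi(n)=F(x)\inv F(xn)$ is independent of $x$, so $\varphi$ is a homomorphism. It is continuous on each root group by \eqref{eq:leaf} and Theorem \ref{thm:height}, and hence it is continuous. The same arguments apply to $F\inv$.
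\end{proof}

\subsection*{Step 3: identifying the isomorphism.}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $\varphi$ preserves commutator subgroups, it matches simple root groups with simple root groups. Two of these fail to commute exactly when they belong to the same place and to adjacent roots. So $\varphi$ induces a bijection $v\mapsto v'$ from $S$ to $S'$, together with graph isomorphisms $\pi_v:\Delta\to\Delta'$. For simple roots $\alpha\neq\beta$, the vector $k\alpha+\beta$ is a root exactly when the $k$-fold commutator $[\bU_\alpha,[\dots,[\bU_\alpha,\bU_\beta]]]$ is nontrivial. So each $\pi_v$ is an isomorphism of Dynkin diagrams. The minimal linearly dependent sets of simple weights are the sets $\{\alpha\}\times S$, and $\chi\mapsto\chi^*$ preserves linear dependence. Hence $\pi_v=\pi$ does not depend on $v$.

Fix $v$, and let $\varphi_\alpha:K_v\to K'_{v'}$ be the additive isomorphism induced on the root group of $\alpha$. For adjacent simple roots $\alpha,\beta$, (R2) shows that $\varphi_\alpha(s)\varphi_\beta(t)$ depends only on $st$. It follows that $\varphi_\alpha/\varphi_\alpha(1)=\varphi_\beta/\varphi_\beta(1)$, and that this map is multiplicative. The diagram is connected, so we obtain a single isomorphism of topological fields $\sigma_v:K_v\to K'_{v'}$. Let $\iota:\bB(K_S)\to\bB'(K'_{S'})$ be the isomorphism induced by $(\sigma_v)$ and $\pi$. Let $t\in\bT'(K'_{S'})$ be the element on which the simple roots take the values $\varphi_\alpha(1)$. Then $\varphi(n)=t\iota(n)t\inv$, since both sides agree on generators. Field isomorphisms preserve the modulus, so $\iota(G)=G'$.

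For a weight $\chi'=(\beta,v')$, write $t_{\chi'}=\log|\beta(t)|_{v'}$. In \eqref{eq:leaf}, take $y$ as large as is allowed. This gives $\chi(h(a))+t_{\chi^*}\le\chi^*(h'f(na))+O(1)$. A quasi-inverse of $f$ gives the opposite inequality. So, with a uniform bound,
\begin{equation}\label{eq:heights}
\chi^*(h'f(na))=\chi(h(a))+t_{\chi^*}+O(1)\qquad(n\in N,\ a\in A).
\end{equation}
Together with Lemma \ref{lem:shadow}, this shows that $f(na)$ is at bounded distance from $F(e)\varphi(n)\iota(a)$. Hence $f$ is at bounded distance from the isomorphism $x\mapsto g\iota(x)g\inv$, where $g=F(e)t$.

The group $\bB(K_S)\rtimes(\Aut(K_S)\times\Aut(\Delta))$ acts faithfully on $N=\bB(K_S)/\bT(K_S)$, and the action of an element is the map $F$ of the corresponding quasi-isometry. So this group maps injectively to $\QI(G)$, and we have just shown that it maps onto $\QI(G)$. Finally, suppose that $\omega\in\Aut(G)$ is at bounded distance from the identity. Then the left translations by $x$ and $\omega(x)$ are equal in $\QI(G)$, so $\omega(x)=x$ for all $x\in G$. This proves uniqueness, and it identifies $\Aut(G)$ with $\QI(G)$.
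\end{proof}

Corollary \ref{cor:classification} follows at once, because $\bB(\OO_S)$ is a uniform lattice in $G$.

\section{Groups quasi-isometric to $G$ are lattices}
\label{sec:lattices}

Let $C=\prod_v\Aut(K_v)$ be the product of the groups of continuous automorphisms. It is a compact subgroup of finite index in $\Aut(K_S)$.

\begin{proof}[Proof of Theorem \ref{thm:rigidity}, part 1]
The left translations of $\Lambda$ give a uniform family of quasi-isometries $f_g$ of $H$, and $g\mapsto f_g(e)$ is a quasi-isometry. Theorem \ref{thm:main} gives a homomorphism $\rho:\Lambda\to\Aut(G)$. If $g\to e$, then $f_g$ is within a fixed distance of the identity on larger and larger balls. For fixed $n\in N$, the element $a\inv n\inv F_g(n)a$ is then bounded for $a$ in larger and larger balls of $A$, so $F_g(n)\to n$. Thus $\rho$ is continuous.

Pass to the open subgroup of finite index on which $\rho$ takes values in $\bB(K_S)\rtimes C$, and write $\rho(g)=nt\sigma$. For each $\alpha\in\Delta$, the function $g\mapsto\sum_v\log|\alpha(t)|_v$ is a homomorphism. Summing \eqref{eq:heights} over $v$ shows that it is bounded, so it vanishes. Hence $\rho(g)\in G\rtimes C$. Now Lemma \ref{lem:shadow} and \eqref{eq:heights} say that $\rho(g)$ is uniformly close to $f_g(e)$. So $\rho$ is a quasi-isometry to $G\rtimes C$, and therefore it is proper with cocompact image.
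\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mostow}]
The group $G\rtimes\Aut(K_S)$ is normal in $\Aut(G)=\QI(G)$, where each of its elements represents its own left translation. An isomorphism between two uniform lattices is a quasi-isometry, so it defines an element $\omega\in\Aut(G)$. The isomorphism intertwines left translations, so it is the restriction of conjugation by $\omega$.
\end{proof}

In characteristic zero $C$ is finite, and part 2 of Theorem \ref{thm:rigidity} follows from part 1. In positive characteristic, it follows from part 1 and the next proposition.

\begin{proposition}
\label{prop:charp}
Suppose that $K$ has characteristic $p>0$ and that $\Phi$ has rank at least two. Then every uniform lattice $\Lambda\subset G\rtimes C$ has finite image in $C$.
\end{proposition}

Write $G\rtimes C=N\rtimes Q$, where $Q=T^1\rtimes C$. The height extends to $Q$, and its kernel $M$ is compact and open. The heights of $\Lambda$ form a lattice in $\fa$ on which every weight takes values in $(\log p)\Z$. Let $M_k$ consist of the pairs $(t,\sigma)$ for which all the elements $\alpha(t)_v$ and $\sigma_v(x)/x$, with $x\in K_v^\times$, are congruent to $1$ modulo the $k$th power of the maximal ideal. The groups $M_k$ are open, normal in $Q$ and pro-$p$, and they form a basis at the identity. The group $NM_k$ is an increasing union of open pro-$p$ subgroups, so its discrete subgroups are $p$-groups. Note also that $\bT(K_S)$ has no element of order $p$.

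Call a normal subgroup of $N$ \emph{standard} if it is a product of root groups, and \emph{rational} if it meets $\Lambda$ in a cocompact subgroup. For the next three lemmas, fix a standard rational subgroup $W\ne N$. Let $\bar N=N/W=\prod_v\bar N_v$, and let $\bar\Lambda$ be the image of $\Lambda$, which is a uniform lattice in $\bar N\rtimes Q$. Put $L=\bar\Lambda\cap\bar N$. For each $v$, some element of $T^1$ contracts all the factors $\bar N_w$ with $w\ne v$. We will also use the fact that the nontrivial elements of a uniform lattice have no conjugates near the identity.

\begin{lemma}
\label{lem:translations}
The group $L$ is nontrivial, and each of its nontrivial elements is nontrivial at every place.
\end{lemma}

\begin{proof}
An element of $\bar N$ which is trivial at some place has conjugates tending to the identity. This proves the second assertion.

Suppose that $L$ is trivial. The group $\bar\Lambda\cap\bar NM_k$ is a uniform lattice in a noncompact group, so it is infinite and contains an element $nm$ of order $p$, with $m=(t,\sigma)\ne e$. Choose $v$ with $m_v\ne e$. Then $\sigma_v$ has order $p$, and $m_v$ acts $\sigma_v$-semilinearly on each root group at $v$. By the additive form of Hilbert's Theorem 90, applied along a central series of $\bar N_v$, we may conjugate $nm$ so that $n_v=e$. Conjugating by $T^1$ then makes the other components of $n$ arbitrarily small, and keeps $m$ in $M_k$. For large $k$, this gives a conjugate too close to the identity.
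\end{proof}

Given $l\in L\setminus\{e\}$, let $l'$ be its conjugate by an element of $\bar\Lambda$ on whose height no weight vanishes.

\begin{lemma}
\label{lem:fix}
The elements of $\bar N\rtimes Q$ commuting with $l$ and $l'$ have finite image in $C$. For large $k$, those in $\bar\Lambda\cap\bar NM_k$ belong to $L$.
\end{lemma}

\begin{proof}
Fix $v$. Among the roots at which $l_v$ has a nonzero coordinate, let $\beta$ be one that is a sum of the fewest simple roots. Conjugation by $n(t,\sigma)$ replaces this coordinate $y$ by $\beta(t)_v\sigma_v(y)$. The same holds for the corresponding coordinate $y'$ of $l'$, and $|y'|\neq|y|$. If both are fixed, then $\sigma_v$ fixes $y'/y$. The field $K_v$ is a finite extension of the closed subfield generated by this element, so there are finitely many possibilities for $\sigma_v$. For large $k$, an element of $\bar\Lambda\cap\bar NM_k$ commuting with $l$ and $l'$ therefore has $\sigma=1$. Its order is a power of $p$, so also $t=1$.
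\end{proof}

\begin{lemma}
\label{lem:centralizer}
Let $Z$ be the centralizer of $L$ in $\bar N$. The preimage of $Z$ in $N$ is standard and rational.
\end{lemma}

\begin{proof}
We have $Z=\prod_vZ_v$, and each $Z_v$ is Zariski closed. So $Z$ is the centralizer in $\bar N$ of a finite set $Y\subset L$, which we may take to contain $l$ and $l'$. A uniform lattice meets the centralizer of any of its finite subsets cocompactly, and the same is then true for open subgroups of this centralizer. Thus $\bar\Lambda$ meets the centralizer of $Y$ in $\bar NM_k$ cocompactly. For large $k$, this intersection lies in $Z$ by Lemma \ref{lem:fix}. This proves rationality.

Fix $v$, and let $\Lambda_v$ be the closure of the projection of $\bar\Lambda$ to $\bar N_v\rtimes Q$. It normalizes $Z_v$. We claim that it contains $\bar N_v$. Choose an element of $\Lambda_v$ whose height contracts $\bar N_v$. It has a fixed point in $\bar N_v$, so after a conjugation we may assume that it is an element $q\in Q$. Consider the set of $n\in\bar N_v$ with $nm\in\Lambda_v$ for some $m\in M$. This set is coarsely dense in $\bar N_v$, because $\bar\Lambda\cap\bar NM$ is cocompact in $\bar NM$. It is invariant under the contraction $q$, so it is dense. The conjugates of $nm$ by $q^{i!}$ converge to $m$, since each $M/M_k$ is finite. So $m$ and $n$ lie in $\Lambda_v$, which proves the claim.

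Thus $Z_v$ is normalized by $\bar N_v$ and by the image $\Lambda_Q$ of $\Lambda$ in $Q$. Let $x\in Z_v$ be nontrivial, and let $\beta$ span an extreme ray of the cone generated by the roots at which $x$ has nonzero coordinates. Choose $q\in\Lambda_Q$ whose height at $v$ vanishes on $\beta$ and is negative on the other roots in that cone. The conjugates of $x$ by $q^{i!}$ converge to its coordinate $x_\beta$, so $x_\beta\in Z_v$. The cone of $x_\beta\inv x$ contains fewer roots. By induction, $Z_v$ is generated by its intersections with the root groups. Each such intersection is Zariski closed in a line and invariant under a contraction, so it is trivial or the whole root group.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:charp}]
Take $W$ to be a maximal standard rational subgroup other than $N$. The centralizer $Z$ contains the center of $\bar N$, so $Z=\bar N$ by Lemma \ref{lem:centralizer}. Therefore $\bar\Lambda\cap\bar NM_k$ acts on the discrete group $L$ through $M_k$. For large $k$ it fixes $l$ and $l'$, and so it lies in $\bar N$ by Lemma \ref{lem:fix}. This means that $\Lambda\cap NM_k\subset N$. Hence $\Lambda\cap N$ is cocompact in $N$, and $\Lambda_Q$ is an extension of a finitely generated abelian group by a finite group. Let $Q_1\subset\Lambda_Q$ be an abelian subgroup of finite index.

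Now take $W$ to be trivial. The projection of $\Lambda\cap N$ to each place is coarsely dense and invariant under a contracting automorphism, so it is dense. Its centralizer in $N$ is therefore the center $\bU_\theta(K_S)$, which is rational by Lemma \ref{lem:centralizer}. Choose $l$ in $\Lambda\cap\bU_\theta(K_S)$.

Since the rank is at least two, there is $q_0\in Q_1$ whose height is nonzero at every place and is killed by every weight $(\theta,v)$. It acts on $\Lambda\cap\bU_\theta(K_S)$ with bounded, hence finite, orbits. So a power of $q_0$ commutes with $l$ and $l'$. By Lemma \ref{lem:fix}, a further power has the form $(t_0,1)$. Every $(t,\sigma)\in Q_1$ commutes with $(t_0,1)$, so $\sigma(t_0)=t_0$. At each place $v$, some $\alpha(t_0)_v$ has modulus different from $1$. As in Lemma \ref{lem:fix}, this leaves finitely many possibilities for $\sigma$.
\end{proof}

This completes the proof of Theorem \ref{thm:rigidity}.

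\begin{thebibliography}{EFW13}

\bibitem[BFS20]{BFS} U. Bader, A. Furman and R. Sauer, \emph{Lattice envelopes}, Duke Math. J. 169 (2020).

\bibitem[Bux04]{Bux} K.-U. Bux, \emph{Finiteness properties of soluble arithmetic groups over global function fields}, Geom. Topol. 8 (2004).

\bibitem[Cap24]{Caplinger} N. Caplinger, \emph{Solvable Baumslag-Solitar lattices}, arXiv:2408.13381.

\bibitem[CTV07]{CTV} Y. de Cornulier, R. Tessera and A. Valette, \emph{Isometric group actions on Hilbert spaces: growth of cocycles}, Geom. Funct. Anal. 17 (2007).

\bibitem[Dym15]{Dymarz} T. Dymarz, \emph{Envelopes of certain solvable groups}, Comment. Math. Helv. 90 (2015).

\bibitem[Dyu00]{Dyubina} A. Dyubina, \emph{Instability of the virtual solvability and the property of being virtually torsion-free for quasi-isometric groups}, Int. Math. Res. Not. (2000).

\bibitem[EFW12]{EFW1} A. Eskin, D. Fisher and K. Whyte, \emph{Coarse differentiation of quasi-isometries I: Spaces not quasi-isometric to Cayley graphs}, Ann. of Math. 176 (2012).

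\bibitem[EFW13]{EFW2} A. Eskin, D. Fisher and K. Whyte, \emph{Coarse differentiation of quasi-isometries II: Rigidity for Sol and lamplighter groups}, Ann. of Math. 177 (2013).

\bibitem[FM98]{FM1} B. Farb and L. Mosher, \emph{A rigidity theorem for the solvable Baumslag-Solitar groups}, Invent. Math. 131 (1998).

\bibitem[FM99]{FM2} B. Farb and L. Mosher, \emph{Quasi-isometric rigidity for the solvable Baumslag-Solitar groups, II}, Invent. Math. 137 (1999).

\bibitem[FM00]{FM3} B. Farb and L. Mosher, \emph{On the asymptotic geometry of abelian-by-cyclic groups}, Acta Math. 184 (2000).

\bibitem[LB25]{LeBoudec} A. Le Boudec, \emph{Rigidity and flexibility results for groups with a common cocompact envelope}, arXiv:2510.24581.

\bibitem[Mag12]{Maggi} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.

\bibitem[Ope26]{OpenAI} OpenAI, \emph{Quasi-isometric recognition of virtually polycyclic groups}, preprint (2026), github.com/openai/math.

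\bibitem[Pen11]{Peng} I. Peng, \emph{Coarse differentiation and quasi-isometries of a class of solvable Lie groups I, II}, Geom. Topol. 15 (2011).

\bibitem[Sha04]{Shalom} Y. Shalom, \emph{Harmonic analysis, cohomology, and the large-scale geometry of amenable groups}, Acta Math. 192 (2004).

\bibitem[Ste68]{Steinberg} R. Steinberg, \emph{Lectures on Chevalley groups}, Yale University, 1968.

\bibitem[TW04]{TW} J. Taback and K. Whyte, \emph{The large-scale geometry of some metabelian groups}, Michigan Math. J. 52 (2004).

\bibitem[Wor07]{Wortman} K. Wortman, \emph{A finitely presented solvable group with a small quasi-isometry group}, Michigan Math. J. 55 (2007).

\end{thebibliography}

\end{document}
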